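\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\om}{\Omega}
\newcommand{\sca}{\mathcal{A}}
\newcommand{\scb}{\mathcal{B}}
\newcommand{\scm}{\mathcal{M}}
\newcommand{\hone}{\mathcal{H}^{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}

\title{H\"older regularity up to the boundary for local minimizers of general nonlinear elastic energies in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
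We prove that strong local minimizers of the planar stored energy
\[E(u)=\int_\om W(x,u,\nabla u)\,dx\]
are H\"older continuous whenever $W(x,y,F)$ is comparable to $|F|^2+h(\det F)$. Here $h$ is convex, nonincreasing and doubling, and $h(s)\to+\infty$ as $s\to0+$. The logarithm and all negative powers are allowed. The integrand need only be measurable: no convexity, smoothness or material symmetry is assumed, and no twist condition is imposed on the minimizer. H\"older continuity holds in the interior if the boundary values are those of a homeomorphism, and up to the boundary if they are those of a bi-Lipschitz map. Nothing stronger is true in this class. The main step is an extension theorem. It replaces the part of a deformation inside a square by a map with positive Jacobian whose energy is bounded linearly by the energy in a surrounding collar.\\[1mm]
Keywords: Nonlinear elasticity, H\"older regularity, determinant constraint, quasiminimizers
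\end{abstract}

\section{Introduction}

This paper concerns the regularity of energy minimizers in two-dimensional nonlinear elasticity, one of the open problems surveyed by Ball \cite{Ba02}. For planar integrals of quadratic growth, regularity theory begins with Morrey's theorem that minimizers are H\"older continuous. That theorem uses only the growth of the integrand, so it applies to every material model with such growth \cite{Mo66,GG}. Our aim is to prove its counterpart for energies which become infinite under total compression.

Let $\om\subset\R^2$ be a bounded Lipschitz domain and let
\begin{equation}\label{E}
E(u)=\int_\om W(x,u(x),\nabla u(x))\,dx .
\end{equation}
We assume only that $W$ is a Borel function and that, for positive constants $c_1,c_2,c_3$,
\begin{equation}\label{growth}
c_1W_0(F)-c_2\le W(x,y,F)\le c_3W_0(F),\qquad W_0(F):=|F|^2+h(\det F).
\end{equation}
The function $h$ satisfies
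\begin{itemize}
\item[(H1)] $h:(0,\infty)\to[1,\infty)$ is convex and nonincreasing;
\item[(H2)] $h(s/2)\le Kh(s)$ for some constant $K$ and all $s>0$;
\item[(H3)] $h(s)\to+\infty$ as $s\to0+$, and $h(s)=+\infty$ for $s\le0$.
\end{itemize}
Examples are $h(s)=1+\log^+(1/s)$ and $h(s)=1+s^{-q}$ with any $q>0$. Volumetric terms of linear growth at infinity are included in \eqref{growth}, since $\det F\le|F|^2$. For polyconvex $W$, the existence of minimizers goes back to \cite{Ba77,BM84}.

Maps of finite energy are continuous, with a logarithmic modulus of continuity \cite{VG76,Sv88}. The classical way to improve this is to compare a minimizer $u$ with $u(x_0)+\eta(u-u(x_0))$, where $\eta$ is a cut-off function. Under (H3) this competitor usually has infinite energy. Conti and Dolzmann \cite{CD} discuss the lack of a cut-off construction which respects the determinant constraint.

Earlier results avoid this difficulty by assuming more about the solution or about $W$. Bauman, Owen and Phillips \cite{BOP} obtain a priori estimates for smooth equilibria of neo-Hookean energies. Fuchs and Seregin \cite{FS} prove H\"older continuity for a class of isotropic energies, provided either $h(0)$ is finite or $(\det\nabla u)^{-1}$ has extra integrability. Foss \cite{Fo} proves partial regularity under an equiintegrability condition on the minimizer. Iwaniec, Kovalev and Onninen \cite{IKO} prove Lipschitz continuity for inner-stationary maps of certain other energies; see \cite{IOPR} for the neo-Hookean problem. Closest to this paper is the work of Bevan \cite{Be}. He treats $\lambda|F|^2+h(\det F)$ for a function $h$ which is logarithmic near $0$ and linear near infinity. He proves interior H\"older continuity of those strong local minimizers which have `positive twist', meaning that they map small circles to star-shaped curves. That hypothesis makes the classical competitor admissible. In the opposite direction, Guerra and Tione \cite{GT} have shown that even smooth, strongly polyconvex planar integrals can have singular minimizers.

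We need no additional hypothesis. Fix an orientation-preserving homeomorphism $u_0$ of $\R^2$ and let
\[
\sca:=\{u\in W^{1,2}(\om,\R^2):\ E(u)<+\infty,\ u=u_0\text{ on }\partial\om\}.
\]
A map $u\in\sca$ is a \emph{strong local minimizer} if $E(u)\le E(v)$ for all $v\in\sca$ with $\|v-u\|_\infty$ sufficiently small. Theorem \ref{t:int} shows that every strong local minimizer is locally H\"older continuous, with an exponent depending only on $K$ and $(c_2+c_3)/c_1$. Theorem \ref{t:bdry} shows that it is H\"older continuous on $\overline\om$ if $u_0$ is bi-Lipschitz. Both results hold for quasiminimizers. They cover anisotropic and non-convex energies, and composites with arbitrarily fine microstructure. Remark \ref{r:sharp} shows that they are optimal in this class.

The proofs rest on a new comparison map. The image $\Gamma$ of the boundary of a square may be far from star-shaped and may touch itself, and any competitor has to fill exactly the region which $\Gamma$ encloses. We measure the near self-contact of $\Gamma$ by a quantity $\scb(\Gamma)$ which, for a good square, is controlled by the energy in a collar. We then fill $\Gamma$ at a cost of at most $C\scb(\Gamma)$. Each boundary point is joined to a fixed root by a path, and the paths pass quickly through the narrow parts of the region, so that little material is compressed there. The result occupies a layer of variable thickness whose inner edge is mapped to a point. We close up that edge and stretch a piece of the collar over the remaining area.

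Several ingredients come from earlier work. The paths are level curves of one component of a Beurling--Ahlfors extension \cite{BA}, transported by a Riemann map. This combination, together with harmonic measure estimates, was used by Kovalev \cite{Ko} to extend Lipschitz embeddings of the circle; see also \cite{KO} for Sobolev extensions. Straightening a curve on a generic grid is a device of \cite{HP,DP}, and the final iteration is Widman's hole-filling \cite{Wi}. What is new is the linear control of $\int h(\det\nabla v)$. We do not treat dimensions $n\ge3$, or energies which grow faster than $|F|^2$ under dilation, and we do not derive the Euler--Lagrange equation.

Section \ref{s:curves} introduces $\scb(\Gamma)$ and estimates it. Section \ref{s:fill} contains the filling construction, the comparison map and the interior theorem. Section \ref{s:bdry} deals with the boundary, and two auxiliary lemmas are proved in the appendix.

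\subsection{Notation}
We identify $\R^2$ with $\mathbb C$ and write $\Hp$ for the upper half-plane. The open disc of centre $x$ and radius $r$ is $B(x,r)$. We put $Q_r=(-r,r)^2$ and $Q(x,r)=x+Q_r$. The circle $\T=\R/\mathbb Z$ carries the distance $|a-b|_\T$. The uncentred Hardy--Littlewood maximal operator is $\scm$, and $\partial_\tau u$ is the derivative of $u$ along a curve. We write
\[E_0(u,G)=\int_GW_0(\nabla u)\,dx .\]
Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $K$.

\section{Non-interpenetration and the near self-contact of deformed curves}\label{s:curves}

\begin{definition}
A \emph{deformation} of an open set $U\subset\R^2$ is a map $u\in W^{1,2}(U,\R^2)$ with $E_0(u,U)<+\infty$. It is \emph{non-interpenetrating} if it is a locally uniform limit of continuous injective maps $U\to\R^2$.
\end{definition}

Every member of $\sca$ is non-interpenetrating, by Lemma \ref{l:youngs}. We collect some standard facts.

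\begin{proposition}\label{p:basic}
Let $u$ be a deformation of $U$, and let $G$ be open and compactly contained in $U$.
\begin{itemize}
\item[(i)] $u$ is continuous, is differentiable a.e., and maps null sets to null sets. For a.e.\ $y\notin u(\partial G)$, the degree $\deg(u,G,y)$ is the number of preimages of $y$ in $G$.
\item[(ii)] $u(G)$ lies in the convex hull of $u(\partial G)$.
\item[(iii)] Composing $u$ on either side with an orientation-preserving bi-Lipschitz map changes $E_0$ by at most a factor depending on $K$ and the bi-Lipschitz constant.
\item[(iv)] If $u$ is non-interpenetrating, then a.e.\ $y$ has at most one preimage.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\det\nabla u>0$ a.e., (i) is contained in \cite{VG76,Sv88} and \cite[Chapter 5]{FG95}. For (ii), let $e$ be a unit vector and suppose that $(e\cdot u-m)^+\in W^{1,2}_0(G)$. The Jacobian of $((e\cdot u-m)^+,e^\perp\cdot u)$ then has integral zero over $G$, so $e\cdot u\le m$ in $G$. Part (iii) follows from (H2) and the chain rule, which applies because preimages of null sets under $u$ are null. Part (iv) follows from (i), since injective maps have degree at most $1$.
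\end{proof}

Suppose that a strip of material is compressed by a factor $\lambda$ along its length and stretched by a factor $V$ across it. The two terms of $W_0$ balance when
\begin{equation}\label{V}
V^2=h(V/\lambda).
\end{equation}
This equation defines a continuous nondecreasing function $V:(0,\infty)\to[1,\infty)$. By (H3), $V(\infty):=\lim_{\lambda\to\infty}V(\lambda)=\infty$.

\begin{lemma}\label{l:V}
There is $\beta=\beta(K)\in[0,1)$ such that
\begin{equation}\label{Vpow}
V(t\lambda)\le Ct^\beta V(\lambda)\qquad\text{for } t\ge1 .
\end{equation}
Moreover, $|F|\,V(|F|/\det F)\le W_0(F)$ whenever $\det F>0$.
\end{lemma}

\begin{proof}
Let $q=\log_2K$, so that $h(s/t)\le Kt^qh(s)$ for $t\ge1$. Put $k=V(t\lambda)/V(\lambda)$. Then $k\le t$ because $h$ is nonincreasing, and \eqref{V} gives $k^2\le K(t/k)^q$. So \eqref{Vpow} holds with $\beta=q/(2+q)$.

Now let $V=V(|F|/\det F)$. If $V\le|F|$ then $|F|V\le|F|^2$. Otherwise $|F|V\le V^2=h(V\det F/|F|)\le h(\det F)$.
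\end{proof}

\begin{definition}
For a closed curve $\Gamma\in W^{1,2}(\T,\R^2)$ put
\[
\Lambda_\Gamma(a)=\sup_{b\ne a}\frac{|a-b|_\T}{|\Gamma(a)-\Gamma(b)|}\in(0,\infty],\qquad
\scb(\Gamma)=\int_\T|\Gamma'|^2+|\Gamma'|\,V(\Lambda_\Gamma)\,da .
\]
\end{definition}

The next lemma controls $\scb$ on the boundary of a good square. Its point is that only the energy in the collar appears.

\begin{lemma}\label{l:good}
Let $u$ be a non-interpenetrating deformation of $Q_4$, and for $x\in\overline Q_3$ put
\[L(x)=\sup\Big\{\frac{|x-x'|}{|u(x)-u(x')|}:\ x'\in\overline Q_3\setminus\{x\}\Big\}.\]
There is $r\in(2,3)$ such that $u|_{\partial Q_r}$ belongs to $W^{1,2}$, $\partial_\tau u\ne0$ $\hone$-a.e.\ on $\partial Q_r$, and
\begin{equation}\label{good}
\int_{\partial Q_r}|\partial_\tau u|^2+|\partial_\tau u|\,V(L)\,d\hone\le CE_0(u,Q_4\setminus Q_1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C=Q_4\setminus\overline Q_1$. By Proposition \ref{p:basic} and the area formula, the image under $u$ of the measure $|\nabla u|\,dx$ on $\mathcal C$ has a density $f\in L^1(\R^2)$. It satisfies $f(u(x))=|\nabla u(x)|/\det\nabla u(x)$ for a.e.\ $x\in\mathcal C$.

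\vspace{1mm}\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{LM}
L(x)\le C\,\scm f(u(x))\qquad\text{for }x\in Q_3\setminus Q_2 .
\end{equation}
Fix $x'\in\overline Q_3\setminus\{x\}$ and put $s_0=|x-x'|/9<1$, so that $B(x,s_0)\subset\mathcal C$. Let $y=u(x)$ and $m(s)=\dist(y,u(\partial B(x,s)))$. Under a continuous injective map, the image of $\partial B(x,s)$ separates the image of $x$ from the image of any point outside $\overline B(x,s)$. Passing to the limit, we obtain
\[m(s)\le m(s_0)\le|u(x)-u(x')|\qquad\text{for }s<s_0 .\]

Suppose first that $\delta:=m(s_0)>0$. If $u(B(x,s_0/2))\subset B(y,\delta/2)$, consider the radial segments which cross the annulus $B(x,s_0)\setminus B(x,s_0/2)$. The image of each has length at least $\delta/2$ inside $B(y,2\delta)$. In the opposite case, consider the circles $\partial B(x,s)$ with $s_0/2<s<s_0$. The image of each meets $\overline B(y,\delta)$ and, by Proposition \ref{p:basic}(ii), has diameter at least $\delta/2$. So it too has length at least $\delta/2$ inside $B(y,2\delta)$. In both cases integration in polar coordinates gives
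\[\int_{B(y,2\delta)}f\,dy=\int_{\mathcal C\cap u^{-1}(B(y,2\delta))}|\nabla u|\,dx\ge\frac{s_0\delta}{4}.\]
Hence $\scm f(y)\ge cs_0/\delta\ge c|x-x'|/|u(x)-u(x')|$. If $m(s_0)=0$, the argument with circles applies to every small $\delta>0$, so $\scm f(y)=\infty$. This proves \eqref{LM}.

\vspace{1mm}\noindent\textbf{Step 2.} The weak type inequality for $\scm$ gives
\[\int_{\{\scm f>\lambda\}}f\,dy\le\int_{\{f>\lambda/2\}}f\,dy+\frac\lambda2\,|\{\scm f>\lambda\}|\le C\int_{\{f>\lambda/2\}}f\,dy .\]
Integrating against $dV(\lambda)$ yields $\int fV(\scm f)\le C\int fV(2f)$. By \eqref{LM} and Lemma \ref{l:V},
\[
\int_{Q_3\setminus Q_2}|\nabla u|V(L)\,dx\le C\int fV(f)\,dy=C\int_{\mathcal C}|\nabla u|\,V\Big(\frac{|\nabla u|}{\det\nabla u}\Big)dx\le CE_0(u,\mathcal C).
\]
Since $\det\nabla u>0$ a.e., Fubini's theorem now provides $r$.
\end{proof}

The curves obtained in this way may touch themselves. They can, however, be approximated by Jordan curves.

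\begin{lemma}\label{l:jordan}
Let $\Gamma\in W^{1,2}(\T,\R^2)$ be a uniform limit of Jordan curves, with $\Gamma'\ne0$ a.e.\ and $\scb(\Gamma)<\infty$. Then there are Jordan curves $\Gamma_n\to\Gamma$ in $W^{1,2}$ such that $\limsup_n\Lambda_{\Gamma_n}\le\Lambda_\Gamma$ a.e.
\end{lemma}

\begin{proof}
Since $V(\infty)=\infty$, we have $\Lambda_\Gamma<\infty$ a.e. Take a square grid of small mesh $\epsilon$. Apply the one-dimensional area formula to the components of $\Gamma$. It shows that, for almost every translate of the grid, $\Gamma$ avoids the vertices and meets the grid at only finitely many parameters $a_i$. At each of these, $\Gamma'(a_i)$ exists and is transversal to the grid, and $\Lambda_\Gamma(a_i)<\infty$. In particular the points $\Gamma(a_i)$ are distinct. They cut $\Gamma$ into arcs, each lying in one cell.

The endpoints of two arcs in the same cell do not interlace on the boundary of that cell. Otherwise, by transversality, any Jordan curve uniformly close to $\Gamma$ would contain two disjoint crosscuts of the cell with interlacing endpoints, which is impossible.

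Replace each arc by its chord, traversed at constant speed. If a chord lies along a side of its cell, replace it in turn by the two equal sides of an isosceles triangle pointing into the cell, with base angle $\eta$. Use the same $\eta$ throughout. As no endpoints interlace, the result is a Jordan curve when $\eta$ is small enough.

Since $\Gamma$ is constant on no interval, the mesh of the partition $\{a_i\}$ tends to $0$ with $\epsilon$. Letting $\epsilon,\eta\to0$, we therefore obtain Jordan curves $\Gamma_n\to\Gamma$ in $W^{1,2}$. Finally,
\[1/\Lambda_{\Gamma_n}\ge1/\Lambda_\Gamma-\scm(\Gamma_n'-\Gamma'),\]
and the last term tends to $0$ a.e.\ along a subsequence.
\end{proof}

\section{A filling construction, a comparison map and H\"older regularity}\label{s:fill}

We work on a cylinder with coordinates $(t,a)\in(0,\infty)\times\T$, taken in that order, so that $t$ plays the part of a radius and $a$ that of an angle. For $H:\T\to[0,\infty)$ write
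\[D_H=\{(t,a):\ 0<t<H(a)\}.\]

\subsection{Filling a Jordan curve}

\begin{proposition}\label{p:fill}
Let $\Gamma\in W^{1,2}(\T,\R^2)$ be a positively oriented Jordan curve with $\scb(\Gamma)<\infty$. There are a function $H:\T\to[0,\infty)$ with $\|H\|_{W^{1,\infty}}\le C$, and a map $v$ belonging to $W^{1,2}((0,T)\times\T,\R^2)$ for every $T$, such that
\begin{itemize}
\item[(a)] $v(t,a)=\Gamma(a)$ for $t>H(a)$;
\item[(b)] the trace of $v$ on $\{t=0\}$ is constant;
\item[(c)] $E_0(v,D_H)\le C\scb(\Gamma)$.
\end{itemize}
The blow-up of $h$ at $0$ is not needed here.
\end{proposition}

\begin{proof}
\textbf{Step 1: conformal coordinates.} Write $\Lambda=\Lambda_\Gamma$. Since $\beta<1$, averaging shows that the origin of $\T$ can be chosen so that
\[g(a):=|\Gamma'(a)|^2+|a|_\T^{-\beta}\,|\Gamma'(a)|\,V(\Lambda(a))\]
has integral at most $C\scb(\Gamma)$. Let $\phi$ map $\Hp$ conformally onto the interior of $\Gamma$, with $\phi(\infty)=\Gamma(0)$. It extends to a homeomorphism of the closures in the Riemann sphere. Hence there is an increasing homeomorphism $A:\R\to(0,1)$ with $\phi=\Gamma\circ A$ on $\R$. Define measures on $\R$ by
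\[\mu(I)=|A(I)|,\qquad \nu(I)=\int_{A(I)}g\,da .\]
Thus $\mu(\R)=1$ and $\nu(\R)\le C\scb(\Gamma)$.

For $z=\xi+i\zeta\in\Hp$ put
\[d(z)=\zeta|\phi'(z)|,\qquad I(z)=[\xi-\zeta,\xi+\zeta],\qquad\mu(z)=\mu(I(z)).\]
For an interval $J$ with centre $\xi_J$ put $z_J=\xi_J+i|J|$ and $d_J=d(z_J)$. By Koebe's theorem, if $z$ and $z'$ are a bounded hyperbolic distance apart, then $d(z)$ and $d(z')$ are comparable and $|\phi(z)-\phi(z')|\le Cd(z)$. Moreover, every interval $J$ satisfies
\begin{equation}\label{beurling}
\diam\phi(J)\ge c\,d_J,\qquad\dist(\phi(z_J),\phi(J))\le C\,d_J .
\end{equation}
These are standard consequences of Beurling's projection theorem, since the harmonic measure of $J$ at $z_J$ is a fixed positive number; see \cite[Chapter 4]{Po}.

\vspace{1mm}\noindent\textbf{Step 2: the paths.} Define a $C^1$ function on $\Hp$ by
\[a(z)=\frac1{2\zeta}\int_{I(z)}A(s)\,ds .\]
Then $\partial_\xi a=\mu(z)/2\zeta>0$ and $|\partial_\zeta a|\le\mu(z)/2\zeta$. So each level set of this function is a path $\zeta\mapsto z(a,\zeta)=\Xi(a,\zeta)+i\zeta$, with $0<a<1$, and
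\begin{equation}\label{Xi}
\partial_a\Xi=2\zeta/\mu(z),\qquad|\partial_\zeta\Xi|\le1 .
\end{equation}
Because $a$ is the mean of $A$ over $I(z(a,\zeta))$, this interval contains the point $\xi_a:=A^{-1}(a)$. The path therefore joins $\xi_a$ to $\infty$.

\vspace{1mm}\noindent\textbf{Step 3: the time along the paths.} For a dyadic interval $J$, let $J^*$ be the concentric closed interval of length $10|J|$. Let $m_J>0$ be the least $\mu$-measure of a subinterval of $J^*$ of length $|J|/8$. Put
\[
\sigma_J=\min\Big\{m_J,\ \frac{d_J}{V(\mu(J^*)/d_J)}\Big\},\qquad \tau_J=\mu(J^*)^{1/4}\sigma_J .
\]
Take a smooth partition of unity $\{\psi_J\}$ on $\Hp$, indexed by the dyadic intervals, with $|\nabla\psi_J|\le C/|J|$ and
\[\spt\psi_J\subset\{|\xi-\xi_J|\le|J|,\ \ |J|/2\le\zeta\le2|J|\}.\]
Define
\begin{equation}\label{time}
\tau=\sum_J\tau_J\psi_J,\qquad t(a,\zeta)=\int_\zeta^\infty\tau(z(a,\zeta'))\,\frac{d\zeta'}{\zeta'},\qquad H(a)=t(a,0).
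\end{equation}
If $z\in\spt\psi_J$, then $J^*\supset[\xi-2\zeta,\xi+2\zeta]$, and $d_J$ is comparable to $d(z)$. With \eqref{Vpow} this gives
\begin{equation}\label{tau}
\tau(z)\le\mu(z),\qquad \frac{d(z)}{\tau(z)}\ge c\,V\Big(\frac{\mu(z)}{d(z)}\Big).
\end{equation}

We claim that
\begin{equation}\label{slope}
H(a)\le C\min\{a,1-a\},\qquad |t(a,\zeta)-t(a',\zeta)|\le C|a-a'| .
\end{equation}
Fix $a$, and translate so that $\xi_a=0$. Put
\[M(s)=\mu([-s,s]),\qquad m(\zeta)=\min\{\mu([\zeta/4,\zeta/2]),\ \mu([-\zeta/2,-\zeta/4])\}.\]
If $z=z(a,\zeta)\in\spt\psi_J$, then $m_J\le m(\zeta)$ and $J^*\subset[-16\zeta,16\zeta]$. Hence
\begin{equation}\label{taum}
\tau(z)+\zeta|\nabla\tau(z)|\le C\,M(16\zeta)^{1/4}\,m(\zeta).
\end{equation}
By Fubini's theorem, $\int_0^\infty m(\zeta)\,d\zeta/\zeta$ is at most $\min\{\mu(-\infty,0),\mu(0,\infty)\}$. This proves the first inequality in \eqref{slope}. By \eqref{Xi} and \eqref{taum}, the second follows if we show that
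\begin{equation}\label{key}
\int_0^\infty M(16\zeta)^{1/4}\,\frac{m(\zeta)}{\mu(z(a,\zeta))}\,\frac{d\zeta}{\zeta}\le C .
\end{equation}

Let $z=z(a,\zeta)$, and let $e\le\zeta$ be the distance from $0$ to the nearer end of $I(z)$. The integrals of $|A-a|$ over the two parts of $I(z)\setminus\{0\}$ are equal. The integral over the shorter part is at most $e\mu(z)$. The longer part has length at least $\zeta$, so the integral over it is at least $\zeta m(\zeta)/2$. Thus
\[m(\zeta)/\mu(z)\le2e/\zeta,\qquad\text{and also}\qquad\mu(z)\ge M(e).\]
Define $b(\zeta)$ by $M(b(\zeta))=M(16\zeta)/2$. Using the first inequality if $e\le b(\zeta)$ and the second otherwise, we find
\begin{equation}\label{two}
\frac{m(\zeta)}{\mu(z)}\le\frac{2m(\zeta)}{M(16\zeta)}+\frac{2b(\zeta)}{\zeta}.
\end{equation}
The contribution to \eqref{key} of the first term in \eqref{two} is at most
\[2\int_0^\infty\int_{\zeta/4}^{\zeta/2}\mu([0,s])^{-3/4}\,d\mu(s)\,\frac{d\zeta}{\zeta}\le2\int_0^\infty\mu([0,s])^{-3/4}\,d\mu(s)\le8 .\]
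For the second term, define $\zeta_k$ by $M(16\zeta_k)=2^{-k}$ for $k\ge1$, and put $\zeta_0=\infty$. On $(\zeta_{k+1},\zeta_k)$ we have $b(\zeta)\le16\zeta_{k+1}$. So this interval contributes at most $32\cdot2^{-k/4}$. Summing over $k$ proves \eqref{key}, and with it \eqref{slope}.

\vspace{1mm}\noindent\textbf{Step 4: the map.} The function $t$ is locally Lipschitz, and $\partial_\zeta t=-\tau/\zeta<0$. So $(a,\zeta)\mapsto(t,a)$ is a locally bi-Lipschitz homeomorphism of $(0,1)\times(0,\infty)$ onto $D_H$. It extends to a homeomorphism of $(0,1)\times[0,\infty]$ onto $\{0<a<1,\ 0\le t\le H(a)\}$. Define $v$ on $D_H$ by
\[v(t(a,\zeta),a)=\phi(z(a,\zeta)),\]
and put $v(t,a)=\Gamma(a)$ for $t\ge H(a)$. We have $z(a,\zeta)\to\xi_a$ as $\zeta\to0$. We also have $z(a,\zeta)\to\infty$ as $\zeta\to\infty$, and as $a$ tends to $0$ or $1$, because $|\xi_a|\le2|z|$. Hence $v$ is continuous on $[0,\infty)\times\T$, with $v(0,\cdot)=\Gamma(0)$. As $H$ is Lipschitz, everything now follows once (c) is proved.

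Write $d,\mu,\tau$ for $d(z),\mu(z),\tau(z)$. By \eqref{Xi} and \eqref{time},
\[dt\,da=\frac{\mu\tau}{2\zeta^2}\,d\xi\,d\zeta,\qquad\det\nabla v=\frac{2d^2}{\mu\tau},\qquad|\partial_tv|\le\frac{\sqrt2\,d}{\tau}.\]
The determinant is positive because $t$ decreases with $\zeta$ and $a$ increases with $\xi$. By \eqref{slope} and \eqref{tau},
\[|\partial_av|\le\frac{2d}{\mu}+|\partial_at|\,|\partial_tv|\le\frac{Cd}{\tau}.\]
Put $\lambda=\mu/d$. By \eqref{tau}, $\det\nabla v\ge cV(\lambda)/\lambda$. So (H2) and \eqref{V} give
\[h(\det\nabla v)\le CV(\lambda)^2\le C(d/\tau)^2 .\]
Therefore $W_0(\nabla v)\le C(d/\tau)^2$. Using $1/\tau\le\sum_J\psi_J/\tau_J$, we conclude that
\begin{equation}\label{sum}
E_0(v,D_H)\le C\int_\Hp\frac{\mu d^2}{\tau}\,\frac{d\xi\,d\zeta}{\zeta^2}\le C\sum_J\mu(J^*)^{3/4}\,\frac{d_J^2}{\sigma_J}.
\end{equation}

\vspace{1mm}\noindent\textbf{Step 5: summation.} We claim that for every dyadic $J$ and every $s\in\R$ there is an interval $I\subset J^*$ with
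\begin{equation}\label{charge}
\dist(s,I)\ge|J|/32\qquad\text{and}\qquad d_J^2/\sigma_J\le C\nu(I).
\end{equation}

Suppose first that $\sigma_J=m_J=\mu(J')$, where $J'\subset J^*$ has length $|J|/8$. One of the two outer quarters of $J'$ lies at distance at least $|J|/32$ from $s$. Call it $I$. By \eqref{beurling} and Koebe's theorem,
\[c\,d_J\le\int_{A(I)}|\Gamma'|\,da\le(\mu(I)\nu(I))^{1/2}\le(m_J\,\nu(I))^{1/2},\]
which gives \eqref{charge}.

Otherwise $d_J^2/\sigma_J=d_JV(\mu(J^*)/d_J)$. Let $I$ be an outer quarter of $J$ at distance at least $|J|/4$ from $s$. By \eqref{beurling} there is a disc $B=B(\phi(z_J),Cd_J)$ with two properties. First, the arc $\phi(I)$ has length at least $cd_J$ inside $B$. Second, each of the two intervals of length $|J|$ abutting $J^*$ contains a point, $\xi_-$ or $\xi_+$, whose image lies in $B$.

Now $A(\xi_+)-A(\xi_-)\ge\mu(J^*)$. So every $a\in(0,1)$ differs from one of $A(\xi_\pm)$ by at least $\mu(J^*)/2$. Also $|a-b|_\T\ge|a|_\T\,|a-b|$ for $a,b\in(0,1)$. Consequently $\Lambda(a)\ge c\,|a|_\T\,\mu(J^*)/d_J$ whenever $\Gamma(a)\in B$. For such $a$, \eqref{Vpow} gives
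\[V(\mu(J^*)/d_J)\le C|a|_\T^{-\beta}\,V(\Lambda(a)).\]
Multiplying by $|\Gamma'(a)|$ and integrating over $\{a\in A(I):\Gamma(a)\in B\}$ proves \eqref{charge}.

To finish, fix $s$ and consider the intervals $J$ with $s\in J^*$. If $\xi$ lies in the corresponding interval $I$, then
\[|J|/32\le|\xi-s|\le10|J|\qquad\text{and}\qquad\mu(J^*)\ge|A(\xi)-A(s)| .\]
By the first of these, a given $\xi$ occurs for only a bounded number of $J$. Hence
\begin{align*}
\sum_J\mu(J^*)^{3/4}\frac{d_J^2}{\sigma_J}&=\int_\R\ \sum_{J:\,s\in J^*}\mu(J^*)^{-1/4}\,\frac{d_J^2}{\sigma_J}\,d\mu(s)\\
&\le C\int_\R\int_\R|A(\xi)-A(s)|^{-1/4}\,d\nu(\xi)\,d\mu(s)\le C\nu(\R),
\end{align*}
since $A$ carries $\mu$ to Lebesgue measure on $(0,1)$. Together with \eqref{sum}, this proves (c).
\end{proof}

\subsection{The comparison map}

We first allow the curve to touch itself.

\begin{lemma}\label{l:limit}
The conclusion of Proposition \ref{p:fill} holds for every curve $\Gamma$ as in Lemma \ref{l:jordan} whose signed area $\frac12\int_\T\Gamma\wedge\Gamma'\,da$ is positive.
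\end{lemma}

\begin{proof}
For $s>0$ put $h_k(s)=h(s+1/k)$. These bounded functions satisfy (H1) and (H2) with the same $K$, and they increase to $h$. Let $V_k\le V$ and $\scb_k$ be the corresponding quantities; each $V_k$ is bounded.

The curves $\Gamma_n$ of Lemma \ref{l:jordan} have positive signed area for large $n$, and so are positively oriented. By Fatou's lemma, $\limsup_n\scb_k(\Gamma_n)\le\scb(\Gamma)$ for each $k$. After relabelling, we may assume that $\scb_k(\Gamma_k)\le2\scb(\Gamma)$.

Apply Proposition \ref{p:fill} to $\Gamma_k$ and $h_k$, obtaining $H_k$ and $v_k$. Along a subsequence, $H_k\to H$ uniformly, and $v_k\rightharpoonup v$ in $W^{1,2}((0,T)\times\T)$ for every $T$. Properties (a) and (b) pass to the limit.

Let $G$ be open and compactly contained in $D_H$. For large $k$ the Jacobians $\det\nabla v_k$ are positive a.e.\ near $\overline G$. By M\"uller's theorem \cite{Mu}, they converge weakly in $L^1(G)$ to $\det\nabla v$. Since $h_j$ is convex and $h_j\le h_k$ for $j\le k$,
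\[\int_G|\nabla v|^2+h_j(\det\nabla v)\le\liminf_{k\to\infty}\int_G|\nabla v_k|^2+h_k(\det\nabla v_k)\le C\scb(\Gamma).\]
Letting $j\to\infty$ and exhausting $D_H$ gives (c).
\end{proof}

Next we transfer the filling to a rectangle. For $2<r<3$, let $R$ be either $Q_r$ or $Q_r\cap\{x_2>0\}$. Parametrize $\partial R$ anticlockwise by $\gamma:\T\to\partial R$, sending $[-1/8,5/8]$ affinely onto the top side and running at constant speed elsewhere. Put
\begin{equation}\label{ell}
\ell(a)=\max\{0,\ 6-16|a-1/4|_\T\},\qquad\Delta=\{\gamma(a)+se_2/6:\ 0\le s<\ell(a)\}.
\end{equation}
Thus $\Delta\subset Q_4\setminus Q_1$ is a triangle of height $1$ standing on the top side of $R$. The union $R\cup\Delta$ is a convex pentagon, compactly contained in $Q_4$.

\begin{proposition}\label{p:comp}
Let $u$ be a non-interpenetrating deformation of $Q_4$. Suppose that $\Gamma=u\circ\gamma$ belongs to $W^{1,2}$, that $\Gamma'\ne0$ a.e., and that $\scb(\Gamma)<\infty$. Then there is a deformation $v$ of $Q_4$, equal to $u$ outside $R\cup\Delta$, with
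\begin{equation}\label{comp}
E_0(v,R\cup\Delta)\le C\big(\scb(\Gamma)+E_0(u,\Delta)\big).
\end{equation}
\end{proposition}

\begin{proof}
The curve $\Gamma$ is a uniform limit of Jordan curves, and its signed area is $\int_R\det\nabla u\,dx>0$. So Lemma \ref{l:limit} applies. Let $H$ and $\hat v$ be the function and the map which it provides. On $\{0<t<H(a)+\ell(a)\}$ define
\[
w(t,a)=\begin{cases}\hat v(t,a)&\text{if }t\le H(a),\\ u\big(\gamma(a)+(t-H(a))e_2/6\big)&\text{if }t>H(a).\end{cases}
\]
The change of variables in the second line is orientation-preserving and uniformly bi-Lipschitz onto the interior of $\Delta$. So the energy of $w$ is bounded by the right-hand side of \eqref{comp}.

Close up the bottom of the cylinder by identifying $(0,a)$ with $(0,-a)$. By (b), $\hat v$ remains a Sobolev map across the resulting seam. Let $P_H$ be the part $\{0\le t\le H(a)+\ell(a)\}$ of this flat surface. On $P_H$ the difference $w-\hat v$ is a $W^{1,2}$ map, because it vanishes for $t\le H(a)$ and, by (a), the two definitions of $w$ match on the graph of $H$. Hence $w\in W^{1,2}(P_H)$. Its trace at the boundary point $(H(a)+\ell(a),a)$ is $u(\gamma(a)+\ell(a)e_2/6)$.

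By Lemma \ref{l:zip} there is an orientation-preserving, uniformly bi-Lipschitz homeomorphism $\Pi$ of $P_H$ onto the closed pentagon, with
\[\Pi(H(a)+\ell(a),a)=\gamma(a)+\ell(a)e_2/6 .\]
Put $v=w\circ\Pi^{-1}$ in $R\cup\Delta$ and $v=u$ elsewhere. The traces agree, and \eqref{comp} follows from Proposition \ref{p:basic}(iii).
\end{proof}

Take $R=Q_r$, with $r$ as in Lemma \ref{l:good}. Then $\Lambda_\Gamma\le C\,L\circ\gamma$, so \eqref{Vpow} and \eqref{good} bound $\scb(\Gamma)$. We obtain the extension theorem announced in the introduction.

\begin{theorem}\label{t:ext}
Let $u$ be a non-interpenetrating deformation of $Q_4$. There is a deformation $v$ of $Q_4$, equal to $u$ near $\partial Q_4$, such that
\[E_0(v,Q_4)\le C\,E_0(u,Q_4\setminus Q_1).\]
\end{theorem}

\subsection{H\"older regularity}

\begin{definition}
A deformation $u$ of $\om$ is a \emph{$\kappa$-quasiminimizer at scale $\rho_0$} if
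\[E_0(u,G)\le\kappa E_0(v,G)\]
whenever $G\subset\om$ is open, $\diam G\le\rho_0$, and $v$ is a deformation of $\om$ with $v-u\in W^{1,2}_0(\om)$ and $v=u$ on $\om\setminus G$.
\end{definition}

\begin{lemma}\label{l:quasi}
A strong local minimizer $u$ of $E$ in $\sca$ is a non-interpenetrating $\kappa$-quasiminimizer at some scale $\rho_0>0$, with $\kappa=(c_2+c_3)/c_1$.
\end{lemma}

\begin{proof}
Let $G$ and $v$ be as in the definition, so that $v\in\sca$. By Lemma \ref{l:youngs}, $u$ is non-interpenetrating, and $u$ and $v$ are continuous on $\overline\om$. By Proposition \ref{p:basic}(ii), both map $G$ into the convex hull of $u(\partial G)$. Hence $\|v-u\|_\infty\le\diam u(\overline G)$, which is uniformly small if $\rho_0$ is small. Then $E(u)\le E(v)$, and \eqref{growth} gives
\[c_1E_0(u,G)-c_2|G|\le c_3E_0(v,G).\]
It remains to note that $|G|\le E_0(v,G)$, since $W_0\ge1$.
\end{proof}

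\begin{theorem}\label{t:int}
Assume {\rm(H1)--(H3)}, and let $u$ be a non-interpenetrating $\kappa$-quasiminimizer at scale $\rho_0$. There are $\alpha\in(0,1)$ and $C$, depending only on $K$ and $\kappa$, such that
\begin{equation}\label{decay}
E_0(u,Q(x,\rho))\le C(\rho/\rho_1)^{2\alpha}\,E_0(u,Q(x,\rho_1))
\end{equation}
whenever $\rho\le\rho_1\le\rho_0/3$ and $Q(x,\rho_1)\subset\om$. Consequently $u\in C^{0,\alpha}_{\rm loc}(\om,\R^2)$.

In particular, if $W$ satisfies \eqref{growth}, then every strong local minimizer of $E$ in $\sca$ is locally H\"older continuous.
\end{theorem}

\begin{proof}
Let $4\rho\le\rho_1$. The rescaling $u\mapsto\rho^{-1}u(x+\rho\,\cdot\,)$ leaves gradients unchanged. So Theorem \ref{t:ext} and quasiminimality give
\[E_0(u,Q(x,\rho))\le C\kappa\,E_0\big(u,Q(x,4\rho)\setminus Q(x,\rho)\big).\]
Adding $C\kappa$ times the left-hand side to both sides, we get
\[E_0(u,Q(x,\rho))\le\frac{C\kappa}{1+C\kappa}\,E_0(u,Q(x,4\rho)).\]
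Iteration gives \eqref{decay}. H\"older continuity then follows from Morrey's Dirichlet growth theorem \cite[Theorem 3.5.2]{Mo66}. The last assertion follows from Lemma \ref{l:quasi}.
\end{proof}

\begin{remark}\label{r:sharp}
\rm No better regularity holds under \eqref{growth}, and the exponent must depend on the constants. To see this we adapt Meyers' example \cite{Me}. On the unit disc, for $0<\theta<1$, let $\mathbf A(x)$ be the symmetric matrix with eigenvalue $\theta^{-1}$ in the radial direction and $\theta$ in the angular direction. Put
\[W(x,F)=\operatorname{tr}\big(F\mathbf A(x)F^T\big)+\log^+(\theta/\det F),\]
with $W=+\infty$ if $\det F\le0$. This integrand is polyconvex and frame-indifferent, and it satisfies \eqref{growth}. The map $u(x)=|x|^{\theta-1}x$ solves $\operatorname{div}(\mathbf A\nabla u_i)=0$ and has $\det\nabla u\ge\theta$. So it minimizes each of the two terms among maps equal to the identity on the boundary. Its H\"older exponent is exactly $\theta$.
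\end{remark}

\section{H\"older regularity up to the boundary}\label{s:bdry}

The map of Proposition \ref{p:comp} agrees with $u$ on three sides of $R$, so one of those sides may lie on $\partial\om$. That side cannot be chosen by averaging. However, its near self-contact is controlled by that of the rest of the curve.

\begin{lemma}\label{l:half}
Let $u$ be a non-interpenetrating deformation of $Q_4$ with $u(x)=x$ for $x_2\le0$. There is a deformation $v$ of $Q_4$, equal to $u$ for $x_2\le0$ and near $\partial Q_4$, such that
\[E_0(v,Q_4)\le CE_0(u,Q_4\setminus Q_1).\]
\end{lemma}

\begin{proof}
Take $r$ from Lemma \ref{l:good} and let $R=Q_r\cap\{x_2>0\}$. Write $\partial R=\Sigma_0\cup\Sigma_1$, where $\Sigma_0$ is the bottom side and $\Sigma_1$ is the union of the other three. For $x\in\partial R$, define $L_R(x)$ in the same way as $L(x)$, but with $x'$ restricted to $\partial R$. Then $L_R\le L$.

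We claim that for $\lambda\ge10$,
\begin{equation}\label{flat}
\hone(\Sigma_0\cap\{L_R>\lambda\})\le C\int_{\Sigma_1\cap\{L_R\ge\lambda/6\}}|\partial_\tau u|\,d\hone .
\end{equation}
Let $x\in\Sigma_0$ with $L_R(x)>\lambda$. Since $u$ is the identity on $\Sigma_0$, there is $x'\in\Sigma_1$ with
\[|u(x')-x|<\delta:=|x-x'|/\lambda<1 .\]
The curve $u(\Sigma_1)$ meets $B(x,\delta)$, and its endpoints are $2r>4$ apart. So it has length at least $\delta$ inside $B(x,2\delta)$.

Suppose that $x''\in\Sigma_1$ and $u(x'')\in B(x,2\delta)$. One of $x$ and $x'$ is at distance at least $\lambda\delta/2$ from $x''$, while the images of both lie within $3\delta$ of $u(x'')$. Hence $L_R(x'')\ge\lambda/6$. Vitali's covering lemma, applied to the discs $B(x,2\delta)$, now gives \eqref{flat}.

Integrating \eqref{flat} against $dV(\lambda)$ and using \eqref{Vpow}, we obtain
\[\int_{\Sigma_0}V(L_R)\,d\hone\le CV(1)+C\int_{\Sigma_1}|\partial_\tau u|\,V(L)\,d\hone .\]
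Here $V(1)\le V(1)^2\le h(1)$. Because $u$ is the identity on half of the collar, $h(1)\le E_0(u,Q_4\setminus Q_1)$. Since $|\partial_\tau u|=1$ on $\Sigma_0$, it follows from \eqref{good} that
\[\scb(u\circ\gamma)\le CE_0(u,Q_4\setminus Q_1).\]
Now apply Proposition \ref{p:comp}. Outside $R\cup\Delta$, the only part of $Q_4$ not in the collar is the lower half of $Q_1$. Its energy is less than that of the lower half of the collar.
\end{proof}

\begin{theorem}\label{t:bdry}
Assume {\rm(H1)--(H3)} and \eqref{growth}, and let $u_0$ be an orientation-preserving bi-Lipschitz homeomorphism of $\R^2$. Then every strong local minimizer of $E$ in $\sca$, and more generally every quasiminimizer belonging to $\sca$, lies in $C^{0,\alpha}(\overline\om,\R^2)$. The exponent $\alpha>0$ depends only on $K$, $\kappa$, $\om$ and the bi-Lipschitz constant of $u_0$.
\end{theorem}

\begin{proof}
In this proof constants may depend on all the data and on $u$. Extend $u$ by $u_0$ outside $\om$. By Lemma \ref{l:youngs}, the extension is a non-interpenetrating deformation of every bounded open set.

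Let $x_0\in\partial\om$. Choose an orientation-preserving bi-Lipschitz homeomorphism $\Psi$ of $\R^2$ with $\Psi(x_0)=0$ and $\Psi(\om)\cap Q_{\rho_1}=Q_{\rho_1}\cap\{x_2>0\}$. The number $\rho_1$ and the bi-Lipschitz constant can be taken independent of $x_0$. Put
\[\tilde u=\Psi\circ u_0^{-1}\circ u\circ\Psi^{-1}.\]
This map is non-interpenetrating, and it is the identity on the lower half of $Q_{\rho_1}$. By Proposition \ref{p:basic}(iii), it is a quasiminimizer on $\Psi(\om)$.

Compare $\tilde u$ on the upper half of $Q_{4\rho}$ with the rescaled map of Lemma \ref{l:half}. For all small $\rho$ this gives
\[E_0(\tilde u,Q_\rho)\le C_1E_0(\tilde u,Q_{4\rho}\setminus Q_\rho),\]
where $C_1$ depends only on the quantities listed in the statement. Filling the hole as before, we find $\alpha>0$, no larger than the exponent in \eqref{decay}, such that
\begin{equation}\label{bdecay}
E_0(u,B(x_0,\rho))\le C\rho^{2\alpha}\qquad\text{for all }x_0\in\partial\om\text{ and }0<\rho\le1 .
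\end{equation}

Now let $x\in\om$ and $\delta=\min\{\dist(x,\partial\om),\rho_0\}$, and let $\rho$ be small. If $\rho\ge\delta/3$, then $B(x,\rho)$ lies in a disc of radius $4\rho$ centred on $\partial\om$. If $\rho<\delta/3$, then \eqref{decay} and \eqref{bdecay} give
\[E_0(u,B(x,\rho))\le C(\rho/\delta)^{2\alpha}E_0(u,Q(x,\delta/3))\le C\rho^{2\alpha}.\]
Since $u_0$ is Lipschitz, it follows that $\int_{B(x,\rho)}|\nabla u|^2\,dx\le C\rho^{2\alpha}$ for all $x\in\R^2$ and all small $\rho$. Morrey's theorem completes the proof.
\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}

The first lemma is well known in various forms; compare \cite{Sv88,IOPR}. We use Youngs' theorem \cite{Yo}: a continuous map of the $2$-sphere onto itself whose fibres are connected is a uniform limit of homeomorphisms.

\begin{lemma}\label{l:youngs}
Let $u\in\sca$ be extended by $u_0$ outside $\om$. Then $u$ is continuous on $\R^2$. On every bounded set it is a uniform limit of continuous injective maps.
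\end{lemma}

\begin{proof}
Let $x_0\in\partial\om$ and work in a bi-Lipschitz boundary chart. Since $\nabla u\in L^2$, there are arbitrarily small half-circles about $x_0$ on which $u$ has arbitrarily small oscillation and takes the values of $u_0$ at the endpoints. The argument for Proposition \ref{p:basic}(ii) uses only traces, so it applies to the enclosed half-discs. Hence $u$ is continuous at $x_0$. It therefore extends to a continuous map of degree one of the Riemann sphere, with $u^{-1}(\infty)=\{\infty\}$.

Let $G$ be bounded and open, and let $y\in u(G)\setminus u(\partial G)$. We claim that $\deg(u,G,y)\ge1$. The image of any nonempty open set contains an open set, because $u$ is a homeomorphism outside $\overline\om$ and is differentiable with positive Jacobian a.e.\ in $\om$. Also $u_0(\partial\om)$ is nowhere dense. So every neighbourhood of $y$ contains a set of positive measure of points $y'\in u(G)\setminus u_0(\partial\om)$. Apply Proposition \ref{p:basic}(i) in $G\cap\om$, and the injectivity of $u_0$ in $G\setminus\overline\om$. For a.e.\ such $y'$, the degree $\deg(u,G,y')$ equals the number of preimages of $y'$ in $G$. This proves the claim.

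If $u^{-1}(y)$ were disconnected, it would be covered by two disjoint bounded open sets, each meeting it. The degree of $u$ would then be at least $2$. So all fibres are connected, and Youngs' theorem applies.
\end{proof}

\begin{lemma}\label{l:zip}
Let $\ell$ be as in \eqref{ell} and let $H:\T\to[0,\infty)$ be Lipschitz. Let $P_H$ be the set $\{0\le t\le H(a)+\ell(a)\}$ with $(0,a)$ and $(0,-a)$ identified, equipped with its flat length metric. Let $\gamma_1:\T\to\partial Y$ be a positively oriented bi-Lipschitz parametrization of the boundary of one of the pentagons $Y=R\cup\Delta$.

Then there is an orientation-preserving bi-Lipschitz homeomorphism $\Pi:P_H\to\overline Y$ with $\Pi(H(a)+\ell(a),a)=\gamma_1(a)$. Its constant depends only on $\|H\|_{W^{1,\infty}}$ and the constant of $\gamma_1$.
\end{lemma}

\begin{proof}
Write $(y,a)$ for the point $(-y,-a)$ when $y<0$. With $\ell_H=H+\ell$, the surface $P_H$ becomes the planar region
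\[\{(y,a):\ 0\le a\le1/2,\ \ -\ell_H(-a)\le y\le\ell_H(a)\},\]
in which each of the end segments $a=0$ and $a=1/2$ is folded in half by $y\sim-y$.

Note that $\ell\ge2$ on $[0,1/2]$. Put $y_1(a)=\max\{-1,\ 1-\ell(-a)\}$, so that $y_1(a)\le1$. Define a map $P_0\to P_H$ on each segment $a=\text{const}$ as follows. Fix $[y_1(a),1]$, map $[1,\ell(a)]$ affinely onto $[1,\ell_H(a)]$, and map $[-\ell(-a),y_1(a)]$ affinely onto $[-\ell_H(-a),y_1(a)]$. The intervals being stretched have length at least $1$ and Lipschitz endpoints, so the map is bi-Lipschitz. On the end segments $y_1=-1$ and the map is odd in $y$, so it respects the folds. It sends the boundary point $(\ell(a),a)$ to $(\ell_H(a),a)$.

The surface $P_0$ is a fixed polyhedral disc, and so it is bi-Lipschitz homeomorphic to the closed unit disc. The same is true, uniformly in $r$, of the convex pentagon $\overline Y$. Finally, a bi-Lipschitz homeomorphism of the unit circle extends radially to one of the disc. This allows us to prescribe the boundary correspondence.
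\end{proof}

\end{document}
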